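\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\DD}{\mathbb D}
\newcommand{\p}{\partial}\newcommand{\eps}{\epsilon}
\newcommand{\G}{\mathcal G}\newcommand{\E}{\mathcal E}
\newcommand{\cD}{\mathcal D}\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}\newcommand{\V}{\mathcal V}
\newcommand{\B}{\mathcal B}\newcommand{\cA}{\mathcal A}
\newcommand{\win}{\omega_{\mathrm{in}}}\newcommand{\reg}{\mathrm{reg}}
\newcommand{\av}[1]{\langle #1\rangle_x}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Nonlinear inviscid damping and resonant boundary effects]{Failure of uniform nonlinear inviscid damping in a finite periodic channel: resonant boundary effects for analytic perturbations}
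\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nonlinear inviscid damping near Couette flow in a finite periodic channel is known for Gevrey perturbations whose vorticity vanishes near the walls, or vanishes there to infinite order at a suitable rate. We prove that no finite order of vanishing suffices for the estimates of this theory, even for entire perturbations. For every $N$, on every analytic neighbourhood of zero in the class of data vanishing to order $N$ at both walls, $\sup_t t^2\|v_2(t)\|_{L^\infty}$ is unbounded. So is every $H^s$ norm, $s>\frac32$, of the vorticity profile. The cause is a resonance between the boundary corrections of the two walls, which starts an echo chain in the middle of the channel.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We consider the 2D Euler equations near Couette flow, $(y,0)$, in the channel $\Omega=\T\times[0,1]$, $\T=\R/2\pi\Z$, with impermeable walls. The perturbation of the vorticity satisfies
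\begin{equation}\label{euler}
\begin{split}
&\p_t\omega+y\p_x\omega+v\cdot\nabla\omega=0,\qquad \omega|_{t=0}=\win,\\
&v=(-\p_y\psi,\p_x\psi),\qquad \Delta\psi=\omega,\qquad \psi|_{y=0,1}=0 .
\end{split}
\end{equation}
Smooth data have unique global smooth solutions. The linearized equation is solved by $\win(x-ty,y)$, and its vertical velocity decays like $t^{-2}$ whatever the boundary values of $\win$ are. For the nonlinear equation one studies the \emph{profile}
\begin{equation}\label{profile}
W(t,x,y)=\omega(t,x+\Theta(t,y),y),\qquad \Theta(t,y)=ty+\int_0^t\av{v_1}(s,y)\,ds ,
\end{equation}
where $\av{\cdot}$ is the average in $x$. After the work of Bedrossian and Masmoudi \cite{BM} on $\T\times\R$, Ionescu and Jia obtained the following result.

\begin{thm}[Damping away from the walls, \cite{IJ}]\label{thm:IJ}
Let $d,\lambda\in(0,\frac18]$. Let $\win$ have mean zero and support in $\T\times[2d,1-2d]$, and let $\delta=\|e^{\lambda\jb{\nabla}^{1/2}}\win\|_{L^2}$ be small enough. Then $W(t)$ converges in a Gevrey space as $t\to\infty$, and
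\[
\|v_2(t)\|_{L^\infty}\lesssim_{d,\lambda}\delta\jb{t}^{-2}.
\]
\end{thm}

This has been extended to spectrally stable monotone shear flows under similar support conditions \cite{IJ2,MZ}. Recently He, Iyer and Zhao \cite{HIZ} replaced the support condition for Couette flow by a quantitative form of vanishing to infinite order. They show that a Gevrey norm of $W(t)$ and the quantity $\jb t^2\|v_2(t)\|_{L^2}$ remain bounded by a multiple of the size of the data.

\subsection{Motivation}

These hypotheses exclude every non-zero analytic perturbation. They go back to Zillinger \cite{Z1,Z2}, who showed that, for the linearization around a monotone flow $U$ with $U''\ne0$ at a wall, the profile generally develops singularities at that wall. He also proved growth of the nonlinear profile under hypotheses on the solution for all times, among them that neither the vorticity perturbation nor the curvature of the mean flow vanishes at the wall \cite{Z2}.

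These singularities sit at the boundary, and they do not affect the linear decay rates \cite{WZZ,Jia,Lu}. For Couette flow they are absent from the linear profile, and the boundary terms in the stream function are $O(t^{-N-2})$ if $\win$ vanishes to order $N$. One might therefore hope that a large finite $N$, together with enough regularity, restores Theorem \ref{thm:IJ}. Whether a finite order of vanishing causes instability is stated as an open question in \cite[Section 1.1]{HIZ}.

The known obstructions in the interior do not decide this question, since they need rough data. The steady states of Lin and Zeng \cite{LZ} are small only in $H^s$, $s<\frac32$. The echo chains of Deng and Masmoudi \cite{DM} (see also \cite{DZ}) start from a high frequency in the data, and these data are small only below Gevrey class $2$.

We show that the two walls produce such a frequency by themselves. For $N\ge1$ let $\mathcal P_N$ be the space of real functions
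\[
\win=y^N(1-y)^N\,q(\cos x,\sin x,y),\qquad q\text{ a polynomial},\qquad \av{\win}=0 .
\]
For $\rho\ge2$ we measure their size by
\[
\|f\|_{\cA_\rho}=\sup\{|f(x,y)|:\ x,y\in\mathbb C,\ |\operatorname{Im}x|\le\rho,\ |y|\le\rho\}.
\]
Every Sobolev, Gevrey or analytic norm on $\Omega$ is dominated by one of these norms.

\subsection{Results for the velocity}

Our first main result says that the decay estimate of Theorem \ref{thm:IJ} fails on every analytic ball, even if its small constant is replaced by an arbitrarily large one.

\begin{thm}\label{thm:v}
Let $N\ge1$, $\rho\ge2$ and $\delta,M>0$. There exists $\win\in\mathcal P_N$ with $\|\win\|_{\cA_\rho}\le\delta$ such that the solution of \eqref{euler} satisfies
\[
\sup_{t\ge0}\,t^2\|v_2(t)\|_{L^\infty(\Omega)}>M .
\]
\end{thm}

\subsection{Results for the vorticity}

The second main result is norm inflation for the profile, in a range of spaces that does not depend on $N$.

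\begin{thm}\label{thm:W}
Let $N\ge1$, $\rho\ge2$, $\delta,M>0$ and $s>\frac32$. There exists $\win\in\mathcal P_N$ with $\|\win\|_{\cA_\rho}\le\delta$ such that
\[
\sup_{t\ge0}\|W(t)\|_{H^s(\Omega)}>M
\quad\text{and}\quad
\sup_{t\ge0}\,t^2\|v_2(t)\|_{L^2(\Omega)}>M\|\win\|_{\cA_\rho}.
\]
\end{thm}

Thus every finite order of vanishing causes instability: the bounds of \cite{IJ,HIZ} on $W$ and on $v_2$ are all lost. (The channel in \cite{HIZ} has width $2$. The width affects only the constants in our proof.)

\begin{rem}
The growth takes place by a time of order $\eps^{-1}\log\eps^{-1}$, where $\eps\approx\|\win\|_{L^\infty}$. As in \cite{DM}, the data depend on $M$. We do not determine the behaviour of these solutions at later times. In particular, we do not claim that any one of them fails to converge to a shear flow.
\end{rem}

\subsection{Outline of the article}
\begin{itemize}
\item Section \ref{sec:pre} fixes the data, describes the mechanism and constructs a background solution.
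\item Section \ref{sec:lin} estimates the linearization around this background. The energy is a variant of the arctangent weight of \cite{Z1,Z2}, and the space-time estimates are of Kato smoothing type \cite{Ka}.
\item Section \ref{sec:bd} shows that the second variation of the solution map exceeds any given power of $t$. The splitting into boundary corrections follows the linear theory \cite{Z2,Jia,Lu}. The recurrence along the echo chain is an adjoint form of the one in \cite{DM}.
\item Section \ref{sec:nl} proves the theorems. It uses high order approximate solutions, following Grenier \cite{Gr}. We do not know the exact growth rates, and instead select a good time as in the lemma of Pliss \cite{Pl}.
\end{itemize}

\section{Preliminaries}\label{sec:pre}

\subsection{Notation and choice of data}\label{sec:data}

Let $K$ be a large even integer. For constants $\theta>0$ and $A\ge2/\theta$ put
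\[
T=e^{K/\theta},\qquad \Lambda=AK,\qquad \eps=\Lambda/T,\qquad \tau=1+t,\qquad z=x-ty .
\]
All statements hold for $K$ large, depending on all other fixed quantities. Constants in $\lesssim$ and $O(\cdot)$ are independent of $K$ and $t$. They may depend on $N,\theta,A$ and on the number of derivatives or terms involved. A constant that depends on none of these is called \emph{absolute}. We write $f\lessapprox g$ or $f=O^*(g)$ if $|f|\lesssim K^Cg$ for some $C$ independent of $K$. Thus $\lessapprox$ ignores powers of $\log T$. An error $O(T^{-\infty})$ is smaller than every power of $T$, together with all its spatial derivatives.

We fix $\theta$ so small that
\begin{equation}\label{theta}
\big(e^{2\rho}(1+2\rho)^4C_*\big)^K\le T^{1/4},
\end{equation}
where $C_*\ge1$ is the absolute constant of Lemma \ref{lem:adj}. The constant $A$ is chosen in Section \ref{sec:nl}.

Fix $\varphi\in C_c^\infty((\frac14,\frac34))$ with $0\le\varphi\le1=\varphi(\frac12)$, and define the polynomials
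\[
\phi^\sharp=\sum_{i}\varphi\Big(\frac i{4K}\Big)\binom{4K}iy^i(1-y)^{4K-i},\quad
\phi_a^\sharp=y^N(1-y)^K,\quad \phi_b^\sharp=y^K(1-y)^N .
\]
The Bernstein polynomial $\phi^\sharp$ is divisible by $y^K(1-y)^K$. On $[0,1]$ it satisfies $|\p_y^r\phi^\sharp|\le\|\varphi^{(r)}\|_\infty$, and $\phi^\sharp(\frac12)\to1$. Our data are
\begin{equation}\label{data}
\win=2\eps\phi^\sharp(y)\cos x+\operatorname{Re}\big((\mu_a\phi_a^\sharp+\mu_b\phi_b^\sharp)e^{iKx}\big),\qquad |\mu_a|,|\mu_b|\le T^{-10}.
\end{equation}
They belong to $\mathcal P_N$, and by \eqref{theta} they satisfy $\|\win\|_{\cA_\rho}\le T^{-1/2}$ and $\|\win\|_{L^\infty}\le3\eps$.

Let $\Sigma=[\frac1K,1-\frac1K]$. Since $(C/K)^K=O(T^{-\infty})$, cutoffs at distance $\sim1/K$ from the walls give functions $\phi,\phi_a,\phi_b$ that differ from these polynomials by $O(T^{-\infty})$ and are supported in $\Sigma$, $[0,1-\frac1K]$ and $[\frac1K,1]$, respectively.

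We write $\G$ for the inverse of the Dirichlet Laplacian, $v[g]=\nabla^\perp\G g$, and
\[
\{f,g\}=\p_xf\,\p_yg-\p_yf\,\p_xg,\qquad D_t=\p_t+y\p_x,\qquad \Gamma=\p_y+t\p_x .
\]
Then $v[f]\cdot\nabla g=\{\G f,g\}$ and $D_tz=\Gamma z=0$. In the bracket, $\p_y$ may be replaced by $\Gamma$.

The norm and inner product of $L^2$ are $\|\cdot\|$ and $(\cdot,\cdot)$. The projection on the mode $e^{ikx}$ is $P_k$, and $f_{\ne}=f-\av f$. The unitary Fourier transform $\hat f(k,\xi)$ is always that of the extension by zero to $\T\times\R$. It turns $D_t$ into $\p_t-k\p_\xi$. Testing $\Delta\psi=g$ with $P_k\psi$ gives
\begin{equation}\label{Hm1}
\|P_kv[g]\|\le\|P_kg\|_{-1}\quad(k\neq0),\qquad \|g\|_{-1}^2:=\sum_{k\ne0}\int\frac{|\hat g(k,\xi)|^2}{k^2+\xi^2}\,d\xi .
\end{equation}
Finally, for integers $r\ge0$,
\[
D_x=\Lambda^{-1}\p_x,\quad D_y=\tau^{-1}\p_y,\quad D^\alpha=D_x^{\alpha_1}D_y^{\alpha_2},\quad \|g\|_r=\sum_{|\alpha|\le r}\|D^\alpha g\| ,
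\]
and $\jb{D_x}$ is the multiplier $\jb{k/\Lambda}$.

\subsection{A model for the instability mechanism}

This subsection is heuristic and is not used in the proofs. Under the linear flow, the stream function of $\phi_ae^{iKx}$ contains a harmonic boundary correction of the form $t^{-N-2}e^{-Ky}e^{iKx}$. It moves with the lower wall. Likewise $\phi_be^{iKx}$ produces $t^{-N-2}e^{-K(1-y)}e^{iK(x-t)}$, which moves with the upper wall.

Neither correction has a critical layer inside the channel. Their product, however, has the phase $2K(x-t/2)$ and moves with the fluid at $y=\frac12$. This is the secondary resonance familiar from the motion of a particle in two waves \cite{ED}.

The resonant field acts on the vorticity $2\eps\phi\cos z$. A field of wavenumber $k$ at time $t$ produces an echo of wavenumber $k-1$ at time $tk/(k-1)$, which is larger by a factor of about $\eps t/k$. For $t\approx T$ and $k\approx K$ this factor is about $A$. Hence $K/2$ echoes gain $A^{K/2}=T^{(\theta/2)\log A}$. For large $A$, this outweighs the initial size $T^{-2N-4}$.

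\subsection{Waves and the background solution}

\begin{defi}
The class $S^\nu$ consists of the $K$-dependent smooth functions $c$ on $[0,\infty)\times[0,1]$ with $|\p_t^i\p_y^rc|\lessapprox\tau^{\nu-i}$ for all $i,r$. A \emph{wave} is an expression
\[
c(t,y)e^{i\vartheta},\qquad \vartheta=jz+lx+m(x-t),
\]
where $c$ is such a symbol and each of $j,l,m$ has the form $pK+q$ with integers $p,q$ independent of $K$. Its wavenumber is $k=j+l+m$. The wave is \emph{regular} if $l=m=0$, \emph{lower} if $l\ne0=m$, \emph{upper} if $l=0\ne m$, and \emph{mixed} otherwise.

The class $\cS^\nu$ consists of the formal series $\sum_{n\ge0}\eps^nf_n$ in which $f_n$ is a finite sum of waves with symbols in $S^{\nu+n/2}$. The number of these waves is independent of $K$.
\end{defi}

We have
\begin{equation}\label{rules}
\eps\cS^\nu\subset\cS^{\nu-1/2},\qquad \{\cS^\nu,\cS^{\nu'}\}\subset\cS^{\nu+\nu'+1}.
\end{equation}
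The additional $1$ in the second rule is absent if both waves are regular, or if both have $j=0$. Moreover
\[
D_t(ce^{i\vartheta})=\big(\p_tc+i(ly+m(y-1))c\big)e^{i\vartheta}.
\]
On regular waves $D_t$ is therefore inverted by integrating the symbol from $t=0$. This maps $\cS^{-2}$ to $\cS^0$, and $\eps^2\cS^0$ to $\eps^2\cS^1\subset\cS^0$. Put $h_k(y)=\sinh(k(1-y))/\sinh k$.

\begin{lem}\label{lem:wave}
Let $ce^{i\vartheta}$ be a wave with $c\in S^\nu$.
\begin{enumerate}
\item[(a)] If $j=0$, then $\G(ce^{i\vartheta})=c'e^{i\vartheta}$ with $c'\in S^\nu$.
\item[(b)] If $j\ne0$ and $k\ne0$, there is $c'\in S^{\nu-2}$ such that
\begin{equation}\label{split}
\begin{split}
\G(ce^{i\vartheta})=c'e^{i\vartheta}&-c'(t,0)h_k(y)e^{i((j+l)x+m(x-t))}\\
&-c'(t,1)h_k(1-y)e^{i(lx+(j+m)(x-t))}.
\end{split}
\end{equation}
If $c=y^r\tilde c$ with $\tilde c\in S^\nu$, then $c'(\cdot,0)\in S^{\nu-r-2}$ and, for $t\ge1$,
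\[
c'(t,0)=(r+1)!\,(ijt)^{-r-2}\tilde c(t,0)+O^*(t^{\nu-r-3}).
\]
The same holds at $y=1$, with $(y-1)^r$ in place of $y^r$.
\item[(c)] If the wave is lower, then on $\{y\ge1/K\}$ there is a unique symbol $c'$ with $D_t(c'e^{i\vartheta})=ce^{i\vartheta}$, and $c'-c/(ily)\in S^{\nu-1}$. The map $c\mapsto c'$ acts pointwise in $y$. The same holds for upper waves on $\{y\le1-1/K\}$, with $m(y-1)$ in place of $ly$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:wave}]
Part (a) is elliptic regularity for $\p_y^2-k^2$, with constants polynomial in $k$.

For (b), extend $c$ by a fixed smooth extension operator to a compactly supported function of $y\in\R$. Let $c'$ be its image under the multiplier $-(k^2+(\xi-jt)^2)^{-1}$. The last two terms in \eqref{split} are harmonic and remove the boundary values. The derivative $\p_t^i\p_\xi^n$ of the multiplier is $O^*((\jb\xi/\tau)^{2+i+n})$, and the Fourier transform of the extension decays rapidly. This gives $c'\in S^{\nu-2}$. Taylor expansion of the multiplier at $\xi=0$ to order $r$ gives the statements on $c'(t,0)$.

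For (c), put $d=ily$ and
\[
c'=\sum_{n<n_0}\frac{(-\p_t)^nc}{d^{n+1}}-\int_t^\infty e^{d(s-t)}\frac{(-\p_s)^{n_0}c(s,y)}{d^{n_0}}\,ds .
\]
This is independent of $n_0$ for large $n_0$, and every symbol bound follows by taking $n_0$ large. Uniqueness holds because no non-zero multiple of $e^{-dt}$ is a symbol.
\end{proof}

We call the last two terms in \eqref{split} the \emph{boundary corrections}. If $c$ vanishes near a wall, the correction from that wall has its symbol in $S^{-\infty}=\bigcap_\nu S^\nu$. In that case we always write it with the phase $\vartheta$ and include it in the first term.

On $[0,T]$, the $n$th term of a series in $\cS^\nu$ and its derivatives $D^\alpha$ are $O^*(T^{-n/2}\tau^\nu)$. We turn series into functions by truncating at an order $n(K)\le K^{1/4}$ that tends to infinity. By a diagonal argument, $n(K)$ can be chosen to grow so slowly that, for each fixed $n$, the sum of the terms of order at least $n$ obeys the bounds of the $n$th term. Identities between series then hold on $[0,T]$ up to $O(T^{-\infty})$.

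\begin{lem}\label{lem:bg}
Let $\bar\omega=2\eps\phi\cos z$. There is a real series $\omega^0\in\eps\cS^0$ of regular waves supported in $\Sigma$ which solves \eqref{euler} with datum $\bar\omega(0)$. With $\psi^0=\G\omega^0$,
\begin{equation}\label{bg0}
\omega^0-\bar\omega\in\eps^2\cS^0+\eps^3\cS^1,\qquad \psi^0_{\ne}\in\eps\cS^{-2},\qquad \av{\omega^0},\av{\psi^0}\in\eps^2\cS^0 .
\end{equation}
After truncation, $\omega^0$ and $v^0=v[\omega^0]$ satisfy on $[0,T]$
\begin{equation}\label{bg}
|D^\alpha(\omega^0-\bar\omega)|\lessapprox T^{-2},\qquad |D^\alpha v^0_1|+\tau|D^\alpha v_2^0|\lessapprox(T\tau)^{-1}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:bg}]
We solve $D_t\omega^0=-\{\psi^0_{\ne},\omega^0\}-\{\av{\psi^0},\omega^0\}$ order by order in $\eps$, starting from $\bar\omega$. Assume the claims for the lower coefficients. By Lemma \ref{lem:wave} and \eqref{rules}, the first bracket lies in $\eps^2\cS^{-2}$. The second lies in $\eps^3\cS^0$ and has average zero in $x$. Both are supported in $\Sigma$. Integration in time gives the claims for the next coefficient. The bounds \eqref{bg} follow from \eqref{bg0}.
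\end{proof}

\section{Estimates for the linearized equations}\label{sec:lin}

Throughout this section $0\le t\le T$. The linearization around $\omega^0$ is
\[
Lg=D_tg+v^0\cdot\nabla g+v[g]\cdot\nabla\omega^0 .
\]
We split its last term as
\begin{equation}\label{react}
v[g]\cdot\nabla\omega^0=\cR g+\cR'g,\qquad \cR g=2\eps t\,\phi\sin z\;v_2[g].
\end{equation}
By \eqref{bg}, $\cR'g$ is a combination of $v_1[g]$ and $v_2[g]$ whose coefficients are $O^*(T^{-1})$, together with their derivatives $D^\alpha$.

\subsection{A weighted energy}

We first show that solutions grow at an exponential rate of at most $C\eps$. The estimate uses only $L^\infty$ bounds on the transporting velocity, which will be important in Section \ref{sec:nl}.

Let $\lambda=C_0\eps\tau$, where $C_0\ge1$ is an absolute constant chosen below. For $k\ne0$ put
\[
w_0=\frac{\lambda^2\,(2+\arctan(\xi/k))}{k^2+(\lambda\xi/\tau)^2},\qquad
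w_1=\frac{\lambda}{\lambda+|k|}\,\frac{2+\arctan(\xi/k)}{1+(\xi/\tau)^2},
\]
and let $w_0=w_1=0$ for $k=0$. Define
\begin{align*}
w(t,k,\xi)&=1+w_0(t,k,\xi)+\sum_{j=-1}^1w_1(t,k-j,\xi+jt),\qquad \|g\|_\E=\|w^{1/2}\hat g\|,\\
\cD&=\sum_{k\ne0}\Big(\lambda(\lambda+|k|)\|P_kg\|_{-1}^2+\frac{\lambda k^2}{\lambda+|k|}\sum_\pm\|P_k(e^{\mp iz}g)\|_{-1}^2\Big).
\end{align*}
We have $w_0\le4\min(\lambda^2/k^2,\tau^2/\xi^2)$ and $w\le13+w_0$. Hence $\|g\|\le\|g\|_\E\lessapprox\|g\|$, and
\begin{equation}\label{divE}
\|\dv F\|_\E\lesssim\|\dv F\|+\lambda\|F_1\|+\tau\|F_2\|\qquad\text{if }F_2|_{y=0,1}=0 .
\end{equation}

\begin{lem}\label{lem:en}
Let $u$ be a smooth real divergence-free field tangent to the walls, and let $\ell[u]=\tau\|u_2\|_{L^\infty}+\eps\tau\|u_1\|_{L^\infty}$. If
\[
D_tg+u\cdot\nabla g+v[g]\cdot\nabla\omega^0=F,
\]
then $\E=\|g\|_\E^2$ satisfies, with an absolute constant $C_1$,
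\[
\dot\E+\tfrac18\cD\le C_1\big(\eps+\tau^{-1}+\ell[u]\big)\E+2\E^{1/2}\|F\|_\E .
\]
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:en}]
In this proof $C$ is absolute and independent of $C_0$.

\emph{The weights.} We claim that
\begin{align*}
(\p_t-k\p_\xi)w_0&\le-\frac{\lambda^2}{k^2+\xi^2}+C\,\frac{1+\lambda}\tau\,w_0,\\
(\p_t-k\p_\xi)w_1&\le-\frac\lambda{\lambda+|k|}\frac{k^2}{k^2+\xi^2}+C\,\frac{1+\lambda}\tau .
\end{align*}
Differentiating the arctangent gives the two negative terms, multiplied by $k^2/(k^2+(\lambda\xi/\tau)^2)$ and by $1/(1+(\xi/\tau)^2)$, respectively. Removing these factors costs at most $3(\lambda/\tau)^2w_0$ and $\lambda/(4\tau)$, and $\lambda/\tau\le1$. The derivatives of the other factors are bounded by the error terms shown.

The shifted weights obey the shifted inequality, and $\lambda^2+\lambda k^2/(\lambda+|k|)\ge\frac12\lambda(\lambda+|k|)$. So the weights contribute at most $-\frac12\cD+C(C_0\eps+\tau^{-1})\E$ to $\dot\E$.

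\emph{Transport.} We have $\operatorname{Re}(u\cdot\nabla g,g)=0$. The identity $u\cdot\nabla g=\dv(ug)$ persists after extension by zero. Since
\[
|\xi|(w-1)\le C\tau w^{1/2},\qquad |k|(w-1)\le C\lambda w^{1/2},
\]
the transport term contributes at most $CC_0\ell[u]\E$.

\emph{The term $\cR g$.} Write $\cR g=\sum_\pm e^{\pm iz}f^\pm$, where $f^\pm=\mp i\eps t\phi\,v_2[g]$. By \eqref{Hm1},
\[
\|\nabla P_kf^\pm\|\le C\eps t|k|\,\|P_kg\|_{-1}.
\]
Let $\mathcal O=\{w_0>64\}$. Outside $\mathcal O$ we have $w\le C$. By the Cauchy--Schwarz inequality, these frequencies contribute at most
\[
C\eps t\sum_{\pm,\,k\ne0}|k|\,\|P_kg\|_{-1}\|P_k(e^{\mp iz}g)\|_{-1}\le CC_0^{-1}\cD .
\]
We fix $C_0$ so that this is at most $\cD/8$. On $\mathcal O$ we have $t\ge1$, $|\xi|\le t/2$ and $w\le8\lambda^2/k^2$. Only vertical frequencies of $f^\pm$ of size at least $t/2$ reach this set. Hence $\|1_{\mathcal O}w^{1/2}\widehat{\cR g}\|\le C\eps\lambda\|g\|_{-1}\le C\eps\cD^{1/2}$, which contributes at most $\cD/8+\eps\E$.

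\emph{The term $\cR'g$.} The part involving $v_{\ne}[g]$ has $\E$-norm
\[
O^*\big(T^{-1}(\cD/\lambda)^{1/2}\big)=O^*\big((T\tau)^{-1/2}\cD^{1/2}\big),
\]
and contributes at most $\cD/8+\E/\tau$. The rest is $\av{v_1[g]}\p_x\omega^0$. Replacing $\omega^0$ by $\bar\omega$ costs $O^*(T^{-2}\|g\|)$. What remains is a sum of $e^{\pm iz}$ times functions of $H^1_0$ norm at most $C\eps\|g\|$. Its part on $\mathcal O$ gains a factor $1/t$ as above, so its $\E$-norm is at most $C\eps\|g\|$.
\end{proof}

\subsection{Space-time estimates and higher derivatives}

In this subsection, norms in time are taken over an interval $[t_0,t]$. Let
\[
\|F\|_Y^2=\|F\|^2_{Y[t_0,t]}=\sum_k\int\Big(\int_{t_0}^t|\hat F(s,k,\eta-ks)|\,ds\Big)^2d\eta .
\]
Then $\|F\|_Y\le\|F\|_{L^1L^2}$ and $\|e^{\pm iz}F\|_Y=\|F\|_Y$.

\begin{lem}\label{lem:kato}
Let $g$ be smooth and $v=v[g]$.
\begin{enumerate}
\item[(a)] $\|g\|_{L^\infty L^2}+\|\p_xv\|_{L^2L^2}\lesssim\|g(t_0)\|+\|D_tg\|_Y$.
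\item[(b)] If $f=f(t,y)$ and $|f|+|\p_yf|\lesssim1$, then $\|e^{\pm iz}fv_2\|_Y\lesssim\|v_{\ne}\|_{L^2L^2}$.
\item[(c)] If $D_tg=\dv F$ with $F_2|_{y=0,1}=0$, then
\[
\|\av{v_1}\|_{L^2L^2}\lesssim T^{1/2}\big(\|g(t_0)\|+\|F_2\|_Y\big).
\]
Moreover, uniformly in $\kappa\ge0$,
\begin{align*}
\Big\|\frac{1_{k\ne0,\,|\xi|\ge\kappa|k|}\,\hat g}{(k^2+\xi^2)^{1/2}}\Big\|_{L^2L^2}
&\lesssim\|g(t_0)\|+\|F_1\|_Y+T^{1/2}\|F_2\|_Y\\
&\quad+\jb\kappa^{-1/2}\int_{t_0}^t\|F_2\|_{Y[t_0,s]}\,ds .
\end{align*}
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:kato}]
We use $\int_\R k^2(k^2+(\eta-ks)^2)^{-1}ds=\pi$. Part (a) follows by integrating $D_tg$ along $\xi=\eta-ks$ and applying \eqref{Hm1}. The Cauchy--Schwarz inequality in $s$ gives $\|fP_kv_2\|_Y\le\sqrt\pi|k|^{-1}\|\nabla(fP_kv_2)\|_{L^2L^2}$, and hence (b).

The first bound in (c) follows from $\p_t\av g=\p_y\av{F_2}$. For the second, put $\mathcal F_i(s')=|\hat F_i(s',k,\eta-ks')|$ and $\xi=\eta-ks$. Apart from the term coming from $g(t_0)$,
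\[
\frac{|\hat g(s,k,\xi)|}{(k^2+\xi^2)^{1/2}}\le\int_{t_0}^t\mathcal F_2\,ds'+\frac1{\jb{s-\eta/k}}\int_{t_0}^t\big(\mathcal F_1+(t-s')\mathcal F_2\big)ds' .
\]
Take the $L^2$ norm over $|s-\eta/k|\ge\kappa$, then in $(k,\eta)$, and apply Minkowski's inequality.
\end{proof}

Using $\p_y^2\psi=g-\p_x^2\psi$ repeatedly, we obtain
\begin{equation}\label{ell}
\|\nabla v[g]\|_r\lessapprox\|g\|_r,\qquad \|D^\alpha v[g]\|_{L^\infty}\lessapprox\|g\|_{|\alpha|+1}.
\end{equation}
The first bound holds with $\lesssim$ when $\tau\ge\Lambda$. We measure the velocity by
\[
\V_r[g](t)=\Lambda\|\jb{D_x}^rv[g]\|_{L^2([t_0,t];L^2)} .
\]
The next lemma shows that $\V_0$ controls all derivatives.

\begin{lem}\label{lem:high}
Let $Lg=F$, and put $\B_r(t)=\V_0[g](t)+\|g(t_0)\|_r+\int_{t_0}^t\|F\|_r\,ds$.
\begin{enumerate}
\item[(a)] $\V_r[g]\lesssim\B_r$ and $\|g(t)\|_r\lessapprox T^{1/2}\B_r(t)$.
\item[(b)] For $t_0=0$ there is an absolute constant $C$ such that, for all $r$,
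\[
\|g(t)\|_r\lesssim T^Ce^{C\eps t}\Big(\|g(0)\|_r+\sup_{s\le t}\|F(s)\|_r\Big).
\]
\item[(c)] Let $t_0\gtrsim T$ and $\sigma'\gtrsim\eps$. If $\B_r(t)\lesssim b\,e^{\sigma't}$ on $[t_0,t']$ for every $r$, then $\|g(t)\|_r\lesssim b\,e^{\sigma't}$ on $[t_0,t']$ for every $r$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:high}]
Let $G_r=\sup_{[t_0,t]}\|g\|_r$ and $G_{-1}=0$. For $|\alpha|\le r$, the $L^2$ energy estimate for $D^\alpha g$, together with \eqref{bg} and \eqref{ell}, gives
\begin{align*}
\frac d{dt}\|D^\alpha g\|&\le\alpha_2\frac\Lambda\tau\|D_x^{\alpha_1+1}D_y^{\alpha_2-1}g\|+\|F\|_r\\
&\quad+O^*\Big(\frac{\|g\|_r}{T\tau}+\|\jb{D_x}^rv[g]\|+\frac{G_{r-1}}T\Big).
\end{align*}
We integrate, argue by induction on $\alpha_2$, and absorb the term $O^*(T^{-1}G_r)$. Induction on $r$ then yields
\[
G_r\lessapprox\B_r+T^{1/2}\V_r .
\]
Next we apply Lemma \ref{lem:kato}(a) to $D_x^ig$ for $i\le r-1$. By Lemma \ref{lem:kato}(b), $\|D_x^i\cR g\|_Y\lesssim\V_{r-1}$. Moreover
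\begin{equation}\label{minor}
\int_{t_0}^t\|\cR'g+v^0\cdot\nabla g\|_{r-1}\,ds\lessapprox T^{-1/2}\V_{r-1}+T^{-1}G_r .
\end{equation}
Thus $\V_r\lesssim\V_{r-1}+\B_r+T^{-3/4}G_r$. Inserting the bound for $G_r$ proves (a) by induction on $r$.

Part (b) follows from (a), from $\V_0\lessapprox T^{1/2}G_0$, and from Lemma \ref{lem:en} with $u=v^0$.

For (c) we may replace $D_y$ by $T^{-1}\p_y$. Then
\[
D_tD^\alpha g=D^\alpha D_tg-\alpha_2\,\eps\,D_x^{\alpha_1+1}D_y^{\alpha_2-1}g .
\]
Let $|\alpha|=r$. The terms of $D^\alpha\cR g$ in which no $y$-derivative falls on $v_2$ have $Y$-norm $\lesssim\V_r$, by Lemma \ref{lem:kato}(b). The others occur only for $r\ge1$, and have $L^2$ norm $\lesssim\eps\|g\|_{r-1}$ by \eqref{ell}. So Lemma \ref{lem:kato}(a), \eqref{minor} and part (a) give
\[
\|D^\alpha g(t)\|\lesssim\B_{r+1}(t)+\eps\int_{t_0}^t\big(\alpha_2\|D_x^{\alpha_1+1}D_y^{\alpha_2-1}g\|+r\|g\|_{r-1}\big)ds .
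\]
Since $\eps/\sigma'\lesssim1$, induction on $r$ and $\alpha_2$ proves (c).
\end{proof}

We also need two product estimates. Put $\mathcal U_r[f]=\max_{i\le r}\|D_x^iv_2[f]\|_{L^\infty}$.

\begin{lem}\label{lem:prod}
We have $\|\mathcal U_r[f]\|_{L^2_t}\lesssim\V_{r+2}[f]$. With $\cD$ computed for $f$,
\begin{align}
\|v[f]\cdot\nabla g\|_r+\|v[f]\cdot\nabla g\|_\E&\lesssim\big(T\,\mathcal U_r[f]+O^*(\|f\|_{r+1})\big)\|g\|_{r+1},\label{prod1}\\
\|v[f]\cdot\nabla g\|_\E&\lesssim\big(T\cD^{1/2}+\Lambda^{3/2}\|f\|\big)\|g\|_2 .\label{prod2}
\end{align}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:prod}]
The one-dimensional Sobolev inequality gives
\begin{equation}\label{sob}
\|P_kv_2\|_{L^\infty}\lesssim|k|^{1/2}\|P_kv\| .
\end{equation}
Summing over $k$ proves the first claim. For \eqref{prod1} we use the product rule, \eqref{divE}, \eqref{ell} and $\tau D_yv_2=-\Lambda D_xv_1$. For \eqref{prod2} we use \eqref{divE} together with
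\[
\|v_2[f]\|_{L^\infty_yL^2_x}\lesssim(\cD/\lambda)^{1/2},\quad
\|v_1[f]\|_{L^\infty_yL^2_x}\lesssim\|f\|,\quad
\|g\|_{L^2_yL^\infty_x}\lesssim\Lambda^{1/2}\|g\|_1,
\]
and note that $\tau(\Lambda/\lambda)^{1/2}\lesssim T$.
\end{proof}

\section{Boundary effects and growth of the second variation}\label{sec:bd}

Let $\omega^a$ and $\omega^b$ solve $Lg=0$ with data $\phi^\sharp_ae^{iKx}$ and $\phi^\sharp_be^{iKx}$, and let
\[
L\omega^{ab}=-\{\G\omega^a,\omega^b\}-\{\G\omega^b,\omega^a\},\qquad \omega^{ab}(0)=0 .
\]
Put $\nu=-N-2$. The main result of this section is the following lower bound.

\begin{prop}\label{prop:growth}
For every $P$ there is $A_0=A_0(P,N,\theta)$ such that $\|\omega^{ab}(T)\|\ge T^P$ if $A\ge A_0$ and $K$ is large.
\end{prop}

We first remove all non-resonant terms from the equation for $\omega^{ab}$. We then test what remains against a solution of the adjoint equation.

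\subsection{Boundary corrections}

In this subsection we work with formal series. The operator $\DD=D_t+\{\psi^0,\cdot\}$ is a derivation of the bracket, and $\DD\omega^0=0$.

Let $\cS_+^\nu$ consist of the series whose part with $j=0$ lies in $\cS^\nu$ and whose remaining part lies in $\cS^{\nu+1/2}$. Define $\cS^\nu_-$ in the same way, with $\cS^{\nu-3/2}$ in place of $\cS^{\nu+1/2}$. The following facts hold for any real order $\nu$. They follow from \eqref{rules}, \eqref{bg0} and Lemma \ref{lem:wave}.
\begin{enumerate}
\item[(F1)] Apart from the boundary corrections, $\G$ maps $\cS_+^\nu$ to $\cS^\nu_-$. Also $\{\cS_-^\nu,\omega^0\}\subset\cS_+^\nu$.
\item[(F2)] The operator $\{\psi^0,\cdot\}$ preserves $\cS^\nu$ and $\cS_\pm^\nu$. Indeed, the part from $\psi^0_{\ne}$ lowers the order by $\frac32$, and the part from $\av{\psi^0}$ lowers it by $1$ and does not change $j$. Since $\psi^0$ vanishes at the walls, the operator also preserves $y^r\cS^\nu$ and $(1-y)^r\cS^\nu$.
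\item[(F3)] Brackets with $\omega^0$ or $\psi^0$ raise the power of $\eps$ and do not change $l$ or $m$.
\end{enumerate}
All wavenumbers below are $K+O(1)$ or $2K+O(1)$, so none of them is zero.

\begin{lem}\label{lem:first}
There is a series $\tilde\omega^a=\omega^a_\reg+V^a$ with $L\tilde\omega^a=0$ and $\tilde\omega^a(0)=\phi_ae^{iKx}$, and a splitting $\G\tilde\omega^a=\psi^a_\reg+\Psi^a$, with the following properties.
\begin{enumerate}
\item[(a)] The series $\omega^a_\reg\in y^N\cS^0$ and $\psi^a_\reg\in\cS^{-2}$ are regular, and $\omega^a_\reg=0$ for $y\ge1-1/K$.
\item[(b)] The series $V^a\in\cS_+^\nu$ and $\Psi^a\in\cS_-^\nu$ are lower, with $l=K+O(1)$, and the waves of $\Psi^a$ vanish at $y=1$. Moreover $V^a=\{\omega^0,X^a\}$, where $X^a\in\cS^\nu_-$ is lower and solves $\DD X^a=\Psi^a$ on $\Sigma$.
\item[(c)] The coefficient of $\eps^0$ in $\Psi^a$ is $\gamma_a(t)h_K(y)e^{iKx}$, where
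\[
|\gamma_a(t)|=(N+1)!\,(Kt)^\nu+O^*(t^{\nu-1})\qquad(t\ge1).
\]
\end{enumerate}
The same holds for $\tilde\omega^b$, with $y$ replaced by $1-y$, with upper waves, and with leading term $\gamma_b(t)h_K(1-y)e^{iK(x-t)}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:first}]
Let $\Psi^a$ be $\G V^a$ plus the boundary correction of $\omega^a_\reg$ from $y=0$, and let $\psi_\reg^a$ be the rest of $\G\omega^a_\reg$. We solve
\begin{align*}
D_tV^a&=-\{\psi^0,V^a\}-\{\Psi^a,\omega^0\},\\
D_t\omega^a_\reg&=-\{\psi^0,\omega^a_\reg\}-\{\psi^a_\reg,\omega^0\},\qquad \omega^a_\reg(0)=\phi_ae^{iKx}-V^a(0),
\end{align*}
order by order in $\eps$. By (F3), the right-hand sides involve only earlier coefficients.

The first right-hand side lies in $\cS^\nu_+$ and is supported in $\Sigma$, so Lemma \ref{lem:wave}(c) applies. The second lies in $y^N(\cS^{-2}+\eps^2\cS^0)$, and we integrate it from $t=0$. Here we use that a symbol supported in $\Sigma$ can be divided by $y^N$ at the cost of a power of $K$. By Lemma \ref{lem:wave}(b), the boundary correction of $\omega^a_\reg$ is lower, has $j=0$, lies in $\cS^\nu$, and has the leading term stated in (c). This closes the induction.

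By (F2), the same induction solves $\DD X^a=\Psi^a$ on $\Sigma$. Both $V^a$ and $\{\omega^0,X^a\}$ are lower solutions of $\DD V=\{\omega^0,\Psi^a\}$. They agree by the uniqueness in Lemma \ref{lem:wave}(c).
\end{proof}

\begin{lem}\label{lem:second}
There are a series $\tilde\omega^{ab}\in\cS^{1/2}$ with $\tilde\omega^{ab}(0)=0$ and a series $E\in\cS^{2\nu}$ on $\Sigma$ such that
\begin{equation}\label{res}
L\tilde\omega^{ab}+\{\G\tilde\omega^a,\tilde\omega^b\}+\{\G\tilde\omega^b,\tilde\omega^a\}=\{E,\omega^0\}.
\end{equation}
The waves of $E$ have $l,m=K+O(1)$. The coefficient of $\eps^0$ in $E$ is $f_0(t,y)e^{iK(2x-t)}$, and
\begin{equation}\label{nonzero}
|f_0(t,\tfrac12)|\gtrapprox e^{-K}T^{2\nu}\qquad\text{for }T/2\le t\le T .
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:second}]
We sort the quadratic terms in \eqref{res} by type.

\emph{Mixed terms.} These are $\{\Psi^a,V^b\}+\{\Psi^b,V^a\}$. Put $V^{ab}=\{V^a,X^b\}$, which is supported in $\Sigma$. By the Jacobi identity,
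\begin{align*}
\DD V^{ab}+\{\Psi^a,V^b\}+\{\Psi^b,V^a\}&=\{\{\omega^0,\Psi^a\},X^b\}+\{\Psi^a,\{\omega^0,X^b\}\}\\
&=\{\{X^b,\Psi^a\},\omega^0\}.
\end{align*}
By \eqref{rules}, $\{X^b,\Psi^a\}\in\cS^{2\nu}$. The part of $V^{ab}$ with $j=0$ comes either from two waves with $j=0$ or from two waves with $j\ne0$, so it lies in $\cS^{2\nu}$. The remaining part lies in $\cS^{2\nu+3/2}$. Hence $\G V^{ab}\in\cS^{2\nu}$. It has no term of order $\eps^0$, because $V^a$ has none.

\emph{Terms that reach the opposite wall.} The lower series $\{\Psi^a,\omega^b_\reg\}$ is supported in $y\ge1/K$, and its waves have $j,l=K+O(1)$. Since $\Psi^a$ vanishes at $y=1$, it belongs to
\[
(1-y)^N\cS^\nu+(1-y)^{N+1}\cS^{\nu+1}.
\]
By (F2) and Lemma \ref{lem:wave}(c), the equation $\DD V'=-\{\Psi^a,\omega^b_\reg\}$ has a solution with the same properties. By Lemma \ref{lem:wave}(b), the boundary correction $\Psi'$ of $V'$ from $y=1$ is mixed and lies in $\cS^{2\nu}$. The rest of $\G V'$ is lower. We define $V''$ and $\Psi''$ in the same way from $\{\Psi^b,\omega^a_\reg\}$, and set
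\[
E=\{X^b,\Psi^a\}+\G V^{ab}+\Psi'+\Psi'' .
\]

\emph{The remaining terms.} Write $\tilde\omega^{ab}=V^{ab}+V'+V''+g$. Then \eqref{res} becomes $Lg=F$, with $g(0)$ prescribed. Here $F$ is the sum of a regular series in $\cS^{-2}$ and of lower and upper series in $\cS^0$ that are supported in $\Sigma$. We solve this equation as in Lemma \ref{lem:first}, with a regular part in $\cS^0$, and lower and upper parts in $\cS_+^0$ supported in $\Sigma$. Only the regular part reaches the walls. Its boundary corrections are lower and upper, so no further mixed waves arise.

\emph{The leading term.} Let $p(y)=h_K(1-y)/(1-y)$. By Lemma \ref{lem:wave}(c), the coefficient of $\eps^0$ in $X^b$ has symbol $-\gamma_bp/(iK)$ modulo $S^{\nu-1}$. So $\{X^b,\Psi^a\}$ contributes $\gamma_a\gamma_b(p'h_K-ph_K')+O^*(t^{2\nu-1})$ to $f_0$. We compute
\[
(p'h_K-ph_K')(\tfrac12)=\frac{K\coth(K/2)+1}{\cosh^2(K/2)}\ge e^{-K}.
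\]
For $1-y\le1/K$, the function $e^Kh_K$ and its derivatives are $O^*(1)$. Modulo $S^{-\infty}$, a boundary correction depends only on the symbol near the wall. Hence $\Psi'$ contributes $O^*(e^{-K}t^{2\nu}+t^{2\nu-1})h_{2K}(1-y)$ to $f_0$, and $h_{2K}(\frac12)\le e^{-K}$. The contribution of $\Psi''$ at $y=\frac12$ obeys the same bound. Since $T^{-1}\le e^{-2K}$, this proves \eqref{nonzero}.
\end{proof}

\subsection{The echo chain}

Since $\G g$ vanishes at the walls, integration by parts gives
\begin{equation}\label{dual}
\frac d{dt}(g,\chi)=(Lg,\chi)+(g,L'\chi),\qquad L'\chi=D_t\chi+\{\psi^0,\chi\}-\G\{\omega^0,\chi\}.
\end{equation}
Put
\[
k_0=\tfrac32K,\quad \eta=(k_0+\tfrac12)T,\quad I_k=\Big[\frac\eta{k+\frac12},\frac\eta{k-\frac12}\Big],\quad T_0=T^{0.99},\quad \hbar=T^{-0.02}.
\]
The intervals $I_k$ with $k_0<k\lessapprox T^{0.01}$ cover $[T_0,T]$. We look for $\chi$ in the form $e^{i\eta y}c$, where $c=\sum_kc_k(t,y)e^{ikz}$, and use the norms
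\[
|c|_r^2=\sum_k\jb{\hbar k}^{2r}\|c_k\|^2_{H^r_\hbar},\qquad \|f\|_{H^r_\hbar}^2=\sum_{i\le r}\|(\hbar\p_y)^if\|^2_{L^2(0,1)}.
\]

\begin{lem}\label{lem:adj}
There is $\chi=e^{i\eta y}c$ with $c(T)=e^{ik_0z}$ and $L'\chi=O(T^{-\infty})$ on $[T_0,T]$. It has a leading part $c^{(0)}$ such that, for all $r$,
\[
|c(t)|_r\lesssim B(t),\qquad |c(t)-c^{(0)}(t)|_r\lesssim T^{-1/2}B(t).
\]
Here $B$ is bounded by a fixed power of $T$, and $B\le(C_*A)^{k-k_0}$ on $I_k$ with an absolute constant $C_*$. On $I_{2K}$ we have $c^{(0)}_{2K+1}=0$, the function $c^{(0)}_{2K-1}$ is independent of time, and
\begin{equation}\label{chain}
|c^{(0)}_{2K-1}(\tfrac12)|\gtrsim A^{K/2}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:adj}]
For $k\ge1$, the Dirichlet Green's function of $\p_y^2-k^2$ is
\[
\G_k(y,y')=-\frac1{2k}\Big(e^{-k|y-y'|}-h_k(y)e^{-ky'}-h_k(1-y)e^{-k(1-y')}\Big).
\]
Let $G_k(t)$ be the operator with kernel $\G_k(y,y')e^{-i(\eta-kt)(y-y')}$. Let $f$ be compactly supported in $(0,1)$. We need three facts:
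\begin{align}
\|G_k(t)f\|_{H^r_\hbar}&\lesssim\jb{\hbar(\eta-kt)}^{-2}\jb{\hbar k}^{r'}\|f\|_{H^{r'}_\hbar},\qquad r'=r'(r),\label{G1}\\
\Big\|\int_{t'}^{t''}G_k(t)f\,dt\Big\|_{H^r_\hbar}&\le Ck^{-2}\|f\|_{H^r_\hbar}\qquad\text{for }k\lessapprox T^{0.01},\label{G2}\\
\int_\R G_k(t)f\,dt&=\frac{2\pi}k\,\G_k(y,y)f(y).\label{G3}
\end{align}
The constant in \eqref{G2} is absolute.

The first part of the kernel acts as the multiplier $-(k^2+(\xi+\eta-kt)^2)^{-1}$. It satisfies \eqref{G1}, and its integral in time is at most $\pi/k^2$ in modulus. For the other two parts, \eqref{G1} follows by integrating by parts in $y'$. The time integral of the second part is $\pi k^{-2}h_k\,\Pi\,e^{-ky}$, where $\Pi$ is the Fourier projection onto an interval, and the third part is similar. Since $\hbar k\to0$, multiplication by $h_k$ or $e^{-ky}$ has norm at most $2$ on $H^r_\hbar$ for large $K$. The same is true of multiplication by $\phi$. This proves \eqref{G2}. Finally, \eqref{G3} is Fourier inversion.

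On $I_k$ we write $L'\chi=0$ as
\begin{equation}\label{model}
\p_tc=\eps\eta\,G_k(t)\big[\phi(c_{k+1}-c_{k-1})\big]e^{ikz}+\mathcal K(t)c .
\end{equation}
The operator $\mathcal K$ collects three kinds of terms. We bound them by \eqref{G1} and \eqref{bg0}, allowing a loss of derivatives.
\begin{itemize}
\item The terms like the first one in \eqref{model}, for modes $l\ne k$. Here $|\eta-lt|\ge T_0/2$, so their size is $O^*((\hbar T_0)^{-2})$.
\item The operators $G_l(t)$ applied to the modes of $i\eta\,\p_x(\omega^0-\bar\omega)c+\{\omega^0,c\}$. Their size is $O^*((\hbar T)^{-1}\jb{\hbar(\eta-kt)}^{-2})$.
\item The transport terms $-i\eta\,\p_x\psi^0c-\{\psi^0,c\}$. Their size is $O^*(\hbar^{-1}T_0^{-2})$.
\end{itemize}
Hence $|\mathcal K(t)c|_r\lesssim\varkappa(t)|c|_{r''}$ for some $r''=r''(r)$, where $\int_{T_0}^T\varkappa\,dt\le T^{-1/2}$.

If $\mathcal K$ is dropped, only $c_k$ changes on $I_k$, while $c_{k\pm1}$ are constant. So by \eqref{G2}, the evolution over any part of $I_k$ has norm at most $1+C\eps\eta/k^2\le C_*A$ in each $|\cdot|_r$. For $t\in I_k$ put
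\[
B(t)=\prod_{k_0<l\le k}(1+C\eps\eta/l^2).
\]
Then $B\le e^{CAK}$, which is a power of $T$. The backward evolution from $t''$ to $t'$ has norm $\lesssim B(t')/B(t'')$.

Let $c^{(0)}$ solve the equation without $\mathcal K$, with $c^{(0)}(T)=e^{ik_0z}$. Let $c^{(n+1)}$ solve it with source $\mathcal Kc^{(n)}$ and final value zero. By Duhamel's formula, $|c^{(n)}|_r\lesssim T^{-n/2}B$. We obtain $c$ by summing the $c^{(n)}$ up to an order that tends to infinity slowly with $K$. Only modes $k\ge K$ then occur.

It remains to compute $c^{(0)}$. The mode $k>k_0$ vanishes after $I_k$ and is constant before $I_k$. Let $b_k$ be its constant value at $y=\frac12$, and let $b_{k_0}=1$. For $k_0<k<2K$, \eqref{G3} and \eqref{G1} give
\[
b_k=-\pi\eps\eta k^{-2}\tanh(k/2)\,\phi(\tfrac12)\,b_{k-1}+O\big(T^{-1/2}(C_*A)^{k-k_0}\big).
\]
Since $\eps\eta k^{-2}\ge\frac38A$ and $3\pi/8>1$, the factor in front of $b_{k-1}$ has modulus at least $A$. Therefore $|b_{2K-1}|\ge A^{K/2-1}(1-O^*(T^{-1/2}C_*^{K/2}))$, and \eqref{theta} gives \eqref{chain}.
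\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
We truncate all series and let $Z$ solve
\[
LZ=\{\omega^0,E\},\qquad Z(0)=0 .
\]
By Lemmas \ref{lem:first}, \ref{lem:second} and \ref{lem:high}(b), $\omega^{ab}=\tilde\omega^{ab}+Z+O(T^{-\infty})$. Also $\|\tilde\omega^{ab}(T)\|\lessapprox T^{1/2}$.

The source and the term $v[Z]\cdot\nabla\omega^0$ are supported in $\Sigma$, and $v^0$ moves points vertically by $O^*(T^{-1})$. So $Z$ vanishes near the walls. By Lemma \ref{lem:high}(b), $\|\Gamma^rZ(T_0)\|\lessapprox T^CT_0^r$, with $C$ independent of $r$. Integrating by parts with $\Gamma e^{i\eta y}=i\eta e^{i\eta y}$ shows that $(Z,\chi)(T_0)=O(T^{-\infty})$. Hence, by \eqref{dual},
\begin{equation}\label{pair}
(Z,\chi)(T)=\int_{T_0}^T(\{\omega^0,E\},\chi)\,dt+O(T^{-\infty}).
\end{equation}

A wave $fe^{i\vartheta}$ of $\{\omega^0,E\}\in\eps\cS^{2\nu+1}$ contributes
\[
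2\pi\int_{T_0}^T\!\int_0^1f\,\overline{c_k}\,e^{i((l+m)t-\eta)y-imt}\,dy\,dt .
\]
Integration by parts in $y$ gains any power of $\jb{\hbar((l+m)t-\eta)}^{-1}$. Up to $O(T^{-\infty})$, only the times with $|(l+m)t-\eta|\le\hbar^{-2}$ contribute. They lie in $I_{l+m}$. Since $l+m=2K+O(1)$, there $t\approx T$ and $B\lesssim B_*:=(C_*A)^{K/2}$.

Consequently the terms of order $\eps^2$ and higher contribute $O^*(\hbar^{-2}T^{2\nu-1/2}B_*)$. Here only finitely many terms need the preceding argument, because $B$ is bounded by a fixed power of $T$. With an error of the same size, we may replace $c$ by $c^{(0)}$ and keep only the following part of the term of order $\eps$:
\[
2K\eps t\,\phi f_0\,e^{iK(2x-t)}(e^{-iz}-e^{iz}).
\]
The wave with $e^{iz}$ does not contribute, because $c^{(0)}_{2K+1}=0$ on $I_{2K}$. In the other wave we freeze the symbol at $t_e=\eta/(2K)\in[T/2,T]$ and extend the time integral to $\R$. The error is again of the size above. With $\xi=2Kt-\eta$, the phase is $\xi(y-\frac12)-\eta/2$. Fourier inversion therefore gives the main term
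\[
(2\pi)^2e^{-i\eta/2}\,\eps t_e\,\phi(\tfrac12)f_0(t_e,\tfrac12)\,\overline{c^{(0)}_{2K-1}(\tfrac12)} .
\]
By \eqref{nonzero}, \eqref{chain} and \eqref{theta},
\[
|(Z,\chi)(T)|\ge T^{2\nu}A^{K/2}\big(e^{-2K}-T^{-1/3}C_*^{K/2}\big)\ge T^{2\nu-1+(\theta/2)\log A}.
\]
Since $\|\chi(T)\|=\sqrt{2\pi}$, the proposition follows by taking $A$ large.
\end{proof}

\section{Implications for nonlinear inviscid damping}\label{sec:nl}

\subsection{Approximate solutions}

Given a real function $\omega_1(0)$, define the Taylor coefficients of the solution map by
\begin{equation}\label{taylor}
L\omega_j=-\sum_{i=1}^{j-1}v[\omega_i]\cdot\nabla\omega_{j-i}\quad(j\ge1),\qquad \omega_j(0)=0\quad(j\ge2).
\end{equation}
Put
\[
t_1=\frac{\log T}\eps=\frac T{A\theta},\qquad \sigma=\frac{\log T}T=\frac\eps{A\theta},\qquad \beta=\frac{\eps^{1/2}}T=\Lambda^{1/2}T^{-3/2}.
\]
From now on $\V_r$ and $Y$ refer to intervals starting at $t_0=t_1$. The number $\beta$ is the size at which the quadratic terms can become comparable to the linear ones.

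\begin{lem}\label{lem:taylor}
There are constants $A$ and $J$ with the following property. For large $K$ there are $t_*\in(t_1,T]$, $j_*\le J$ and
\[
\omega_1(0)=\operatorname{Re}\big((\mu_a\phi_a^\sharp+\mu_b\phi_b^\sharp)e^{iKx}\big),\qquad |\mu_a|=|\mu_b|\le T^{-11},
\]
such that $\V_0[\omega_{j_*}](t_*)=\beta$. With $\zeta(t)=e^{-\sigma(t_*-t)}$, for all $j$ and $r$,
\begin{align}
\|\omega_j(t)\|_r&\lesssim T^{-11j}&&\text{on }[0,t_1],\label{early}\\
\|\omega_j(t)\|_r+\V_r[\omega_j](t)&\lesssim\beta\zeta(t)^j&&\text{on }[t_1,t_*].\label{late}
\end{align}
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:taylor}]
\emph{Choice of the data.} First let $|\mu_a|=|\mu_b|=1$. Since $e^{\eps t_1}=T$, Lemma \ref{lem:high}(b), \eqref{prod1} and \eqref{ell} give $\|\omega_j\|_r\lesssim T^{C(2j-1)}$ on $[0,t_1]$, by induction on $j$. Thus $\|\omega_j\|_r\lesssim T^{C_2j}$ there, with an absolute constant $C_2$.

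We fix $A$ so that Proposition \ref{prop:growth} holds with $P=2C_2+31$. Then we fix an integer $J\ge\max(2,C_1A\theta)$, so that $J\sigma\ge C_1\eps$.

As a function of $(\mu_a,\mu_b)$, $\omega_2$ is a trigonometric polynomial in which the coefficient of $\mu_a\mu_b$ is $\frac14\omega^{ab}$. We can therefore choose $\mu_a,\mu_b$ so that $\|\omega_2(T)\|\ge T^{2C_2+30}$. Let
\[
Q(t)=\max_{j\le J}\big(\beta^{-1}\V_0[\omega_j](t)\big)^{1/j}.
\]
Lemma \ref{lem:high}(a), applied to $\omega_1$ and then to $\omega_2$, gives $\|\omega_2(T)\|\le T^4(T^{C_2}+Q(T))^2$. Hence $Q(T)\ge T^{C_2+12}$.

Let $t_*$ maximize $e^{-\sigma t}Q(t)$ on $[t_1,T]$. Since $e^{\sigma T}=T$, we have $Q(t_*)\ge T^{C_2+11}$. We divide $\omega_1(0)$ by $Q(t_*)$, which divides $\omega_j$ by $Q(t_*)^j$. Then \eqref{early} holds, and
\begin{equation}\label{low}
\V_0[\omega_j](t)\le\beta\zeta(t)^j\qquad(j\le J,\ t_1\le t\le t_*),
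\end{equation}
with equality at $t=t_*$ for some $j=j_*$. Since $\zeta\ge1/T$, the bound in \eqref{early} is at most $T^{-8}\beta\zeta^j$.

\emph{A Gronwall estimate.} Suppose that, on $[t_1,t']$, the energy of $g$ satisfies
\[
\dot\E+\tfrac1{16}\cD\le(C_1\eps+\varpi)\E+2\E^{1/2}\|F\|_\E,\qquad \varpi\ge0,\quad \int\varpi\,dt\lesssim1 .
\]
Suppose also that $\E(t_1)^{1/2}+\int_{t_1}^t\|F\|_\E\,ds\le b\,\zeta(t)^j$ for a real number $j\ge\frac34J$. The growth rate of $\E^{1/2}$ is $\frac12C_1\eps$, while $j\sigma\ge\frac34C_1\eps$. Gronwall's inequality and an integration by parts in time therefore give $\E^{1/2}\lesssim b\zeta^j$. Integrating the differential inequality once more, and using $\cD\gtrsim\Lambda^2\|v_{\ne}[g]\|^2$, we obtain
\begin{equation}\label{gron}
\|g(t)\|+\Lambda\|v_{\ne}[g]\|_{L^2([t_1,t];L^2)}\lesssim b\,\zeta(t)^j .
\end{equation}

\emph{Proof of \eqref{late}.} We argue by induction on $j$. If \eqref{late} holds for $i$ and $i'$, then Lemma \ref{lem:prod} and the identity $T\beta\eps^{-1/2}=1$ give
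\begin{equation}\label{quad}
\int_{t_1}^t\Big(\|v[\omega_i]\cdot\nabla\omega_{i'}\|_r+\|v[\omega_i]\cdot\nabla\omega_{i'}\|_\E+T\|v_2[\omega_i]\,\omega_{i'}\|\Big)ds\lesssim\beta\zeta(t)^{i+i'} .
\end{equation}
By Lemma \ref{lem:high}(a) and (c), it therefore suffices to show $\V_0[\omega_j]\lesssim\beta\zeta^j$. For $j\le J$ this is \eqref{low}.

For $j>J$, Lemma \ref{lem:en} with $u=v^0$ gives \eqref{gron} for $g=\omega_j$, with $b\approx\beta$. It remains to bound $\av{v_1[\omega_j]}$. We have $D_t\omega_j=\dv F$, where
\[
F=-v[\omega_j]\,\omega^0-v^0\omega_j-\sum_iv[\omega_i]\,\omega_{j-i}.
\]
We apply Lemma \ref{lem:kato}(b) to $v_2[\omega_j]\bar\omega$, and estimate the other terms in $L^1L^2$ by \eqref{bg} and \eqref{quad}. This yields
\begin{equation}\label{flux}
\|F_2\|_{Y[t_1,t]}\lesssim T^{-1}\beta\zeta(t)^j .
\end{equation}
Lemma \ref{lem:kato}(c) now gives $\Lambda\|\av{v_1[\omega_j]}\|_{L^2L^2}\lessapprox T^{-1/2}\beta\zeta^j$.
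\end{proof}

Next we show that a fixed fraction of the velocity of $\omega_{j_*}$ is vertical.

\begin{lem}\label{lem:vert}
There is an interval $I_*\subset[t_1,t_*]$ of length $O(1/\eps)$ such that the seminorm
\[
q(g)=\beta^{-1}\Lambda\|v_2[g]\|_{L^2(I_*;L^2)}=T^2\eps^{1/2}\|v_2[g]\|_{L^2(I_*;L^2)}
\]
satisfies $q(\omega_{j_*})\gtrsim1$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:vert}]
Let $g=\omega_{j_*}$, $\psi=\G g$, $v=v[g]$ and $b=\beta/\Lambda$. All norms in this proof are in $L^2([t_1,t_*];L^2)$, unless indicated. We have $\|v\|=b$.

By \eqref{late}, the bound \eqref{flux} also holds for $j=j_*$, and $\|F_1\|_Y\lessapprox T^{-1/2}\beta$. Since $\int_{t_1}^{t_*}T^{-1}\beta\zeta\,dt\lesssim b$, Lemma \ref{lem:kato}(c) gives $\|\av{v_1}\|=o(b)$ and
\[
\big\|1_{k\ne0,\,|\xi|\ge\kappa|k|}(k^2+\xi^2)^{-1/2}\hat g\big\|\lesssim\big(\jb\kappa^{-1/2}+o(1)\big)b .
\]
We split $\|v_{\ne}\|^2=-\int(\psi_{\ne},g)\,dt$ at $|\xi|=\kappa|k|$. Below this threshold, $(k^2+\xi^2)^{1/2}|\hat\psi|\le\jb\kappa|\hat v_2|$. Hence
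\[
b^2\lesssim\jb\kappa\|v_2\|\,b+\big(\jb\kappa^{-1/2}+o(1)\big)b^2 .
\]
Choosing a large constant $\kappa$ gives $\|v_2\|\gtrsim b$. By \eqref{low}, the times $t\le t_*-C/\sigma$ contribute at most $e^{-C}b$ to this norm. For large $C$ they can be discarded.
\end{proof}

For real $\mu$, let $\omega^\mu$ be the solution of \eqref{euler} with datum $2\eps\phi^\sharp\cos x+\mu\,\omega_1(0)$, and let $v^\mu$ be its velocity. For bounded $\mu$ this datum has the form \eqref{data}. For a fixed integer $n$ put
\[
p^\mu=\sum_{j=1}^n\mu^j\omega_j,\qquad g^\mu=\omega^\mu-\omega^0-p^\mu,
\]
\[
\Xi=T^{-1/4}+\beta^{-1}\max_{j\le n}\|v_2[\omega_j]\|_{L^2([t_1,t_*];L^\infty)} .
\]
By Lemma \ref{lem:prod} and \eqref{late}, $\Xi\lesssim1$.

\begin{lem}\label{lem:comp}
For every $M'$ there is $n_0(M')\ge J$ with the following property. Let $n\ge n_0(M')$ and $R\ge1$ be fixed, and let $|\mu|\le R$ and $t'\le t_*$. Suppose that
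\begin{equation}\label{H}
\int_s^t\ell[v^\mu]\,ds'\le M'\log\frac{2(1+t)}{1+s}\qquad(0\le s\le t\le t').
\end{equation}
Then
\[
\sup_{[0,t']}\|g^\mu\|+\Lambda\|v_{\ne}[g^\mu]\|_{L^2([t_1,t'];L^2)}\lesssim\beta|\mu|^{n+1}\,\Xi^{1/4}+O(T^{-\infty}).
\]
The second term on the left is omitted if $t'\le t_1$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{lem:comp}]
The function $g=g^\mu$ satisfies $g(0)=O(T^{-\infty})$ and
\[
D_tg+v^\mu\cdot\nabla g+v[g]\cdot\nabla\omega^0=-v[g]\cdot\nabla p^\mu-F+O(T^{-\infty}),
\]
where
\[
F=\sum_{i,j\le n<i+j}\mu^{i+j}v[\omega_i]\cdot\nabla\omega_j .
\]
All growth factors below are bounded by powers of $T$, so we omit the errors $O(T^{-\infty})$.

We apply Lemma \ref{lem:en} with $u=v^\mu$. By \eqref{prod2} and $\|p^\mu\|_2\lesssim\beta\zeta$,
\[
2\E^{1/2}\|v[g]\cdot\nabla p^\mu\|_\E\le\tfrac1{16}\cD+C(\eps\zeta^2+\Lambda^{3/2}\beta)\E .
\]
The coefficient of $\E$ here has a bounded integral over $[0,t_*]$.

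On $[0,t_1]$, the growth factor of $\E$ is $O(T^{C_1(2+M')})$ by \eqref{H}, and $\|F\|_\E\lessapprox|\mu|^{n+1}T^{1-11(n+1)}$ by \eqref{early}. If $n_0(M')$ is large, it follows that $\E^{1/2}\lesssim|\mu|^{n+1}T^{-5(n+1)}$ there.

For $t\ge t_1$, \eqref{quad} and \eqref{prod1} give
\[
\E(t_1)^{1/2}+\int_{t_1}^t\|F\|_\E\,ds\lesssim\beta|\mu|^{n+1}\min(\zeta^{n+1},\Xi)\le\beta|\mu|^{n+1}\,\Xi^{1/4}\zeta^{\frac34(n+1)} .
\]
By \eqref{H}, the function $\tau^{-1}+\ell[v^\mu]$ has a bounded integral over $[t_1,t']$. The claim follows from \eqref{gron}.
\end{proof}

We recover the coefficients of $p^\mu$ from its values. For every seminorm $q'$ and every $\mu_0>0$, Lagrange interpolation gives
\begin{equation}\label{lagr}
\mu_0^j\,q'(\omega_j)\le C_n\max_{|\mu|\le\mu_0}q'(p^\mu)\qquad(1\le j\le n).
\end{equation}

\subsection{Failure of the decay estimate}

\begin{proof}[Proof of Theorem \ref{thm:v}]
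Suppose that $\|v_2(t)\|_{L^\infty}\le Mt^{-2}$ for all $t>0$ and all $\win\in\mathcal P_N$ with $\|\win\|_{\cA_\rho}\le\delta$. For each fixed $R$ and large $K$, this applies to $\omega^\mu$ for $|\mu|\le R$. We show that the assumption makes the quadratic terms negligible, so that $p^\mu$ remains accurate for large $\mu$.

\emph{Step 1: verification of \eqref{H}.} The bound $|\omega^\mu|\le3\eps$ is conserved. Hence $|v_2^\mu|\lesssim\min(\eps,t^{-2})$, and $\psi_{\ne}$ obeys the same bound. After odd reflection at the walls, the standard interpolation inequality gives
\[
\|\nabla\psi_{\ne}\|_{L^\infty}\lesssim\|\psi_{\ne}\|_{L^\infty}^{1/2}\|\Delta\psi_{\ne}\|_{L^\infty}^{1/2}\lesssim\eps^{1/2}/\tau .
\]
The average $\av{v_1^\mu}$ vanishes initially and satisfies $\p_t\av{v_1^\mu}=\av{v_2^\mu\omega^\mu}$. It is therefore $O(\eps^{3/2})$. It follows that $\ell[v^\mu]\le(4M+1)/\tau$ on $[0,T]$. So \eqref{H} holds with $M'=4M+1$ and $t'=t_*$. We fix $n=n_0(M')$.

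\emph{Step 2: $\Xi\to0$ as $K\to\infty$.} For $\kappa\ge1$, let $\Pi_\kappa$ be a smooth Fourier cutoff in $x$ which equals $1$ for $|k|\le\kappa\Lambda$ and $0$ for $|k|\ge2\kappa\Lambda$. Put
\[
q_\kappa(g)=\beta^{-1}\|\Pi_\kappa v_2[g]\|_{L^2([t_1,t_*];L^\infty)} .
\]
By our assumption and \eqref{bg}, $q_\kappa(\omega^\mu-\omega^0)\lesssim\beta^{-1}T^{-3/2}=\Lambda^{-1/2}$. By \eqref{sob} and Lemma \ref{lem:comp}, for $|\mu|\le1$,
\[
q_\kappa(g^\mu)\lesssim\kappa\beta^{-1}\Lambda\|v_{\ne}[g^\mu]\|_{L^2L^2}\lesssim\kappa|\mu|^{n+1}+o(1).
\]
Thus \eqref{lagr} gives $\limsup_Kq_\kappa(\omega_j)\lesssim\kappa\mu_0$ for $j\le n$ and every $\mu_0\in(0,1)$. Hence $q_\kappa(\omega_j)\to0$. On the other hand, \eqref{sob} and \eqref{late} give
\[
\beta^{-1}\|(1-\Pi_\kappa)v_2[\omega_j]\|_{L^2L^\infty}\lesssim\kappa^{-1}.
\]
Since $\kappa$ is arbitrary, $\Xi\to0$.

\emph{Step 3: contradiction.} Fix $R\ge1$. By Step 2 and Lemma \ref{lem:comp}, $q(g^\mu)\to0$ uniformly for $|\mu|\le R$. Since $|I_*|\lesssim1/\eps$ and $t\gtrsim T$ on $I_*$, our assumption gives $q(\omega^\mu-\omega^0)\le C$, with $C$ independent of $R$. Hence $q(p^\mu)\le C+1$ for $|\mu|\le R$ and large $K$. By Lemma \ref{lem:vert} and \eqref{lagr},
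\[
R\lesssim R^{j_*}q(\omega_{j_*})\le C_n(C+1),
\]
with constants independent of $R$. This is false for large $R$.
\end{proof}

\subsection{Norm inflation}

\begin{proof}[Proof of Theorem \ref{thm:W}]
Fix $0<\gamma<\frac18$ with $s-\frac32-2\gamma s>0$. Let $\mu_0=T^{-\gamma/J}$, and fix $n\ge\max(n_0(1),10J/\gamma)$.

\emph{Step 1: the velocity.} Let $|\mu|\le\mu_0$, and suppose that $\|g^\mu\|\le T^{-8}$ on an interval $[0,t']\subset[0,t_*]$. Since $|g^\mu|\le1$, we have $\|v[g^\mu]\|_{L^\infty}\lesssim\|g^\mu\|_{L^4}\le T^{-4}$. Together with \eqref{bg}, \eqref{ell} and Lemmas \ref{lem:prod} and \ref{lem:taylor}, this gives
\[
\int_0^{t'}\ell[v^\mu]\,dt\lessapprox\mu_0 .
\]
So \eqref{H} holds with $M'=1$, and Lemma \ref{lem:comp} improves the bound to $\|g^\mu\|\le T^{-10}$. By continuity, this bound holds on $[0,t_*]$.

By Lemma \ref{lem:vert} and \eqref{lagr}, we can choose $|\mu|\le\mu_0$ with $q(p^\mu)\gtrsim T^{-\gamma}$. Then $q(\omega^\mu)\gtrsim T^{-\gamma}$, so $t^2\|v_2^\mu(t)\|\gtrsim T^{-\gamma}$ for some $t\in I_*$. Since $\|\win\|_{\cA_\rho}\le T^{-1/2}$, this proves the second inequality of the theorem.

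\emph{Step 2: a lower bound in $H^1$.} Let $\Pi$ be the Fourier multiplier $1_{k\ne0}\varsigma(\xi/t_1)$, where $\varsigma$ is a smooth cutoff supported in $[-\frac12,\frac12]$ and equal to $1$ on $[-\frac14,\frac14]$. For $t\ge t_1$, on its support we have
\[
|\xi\pm t|\ge t/2,\qquad |\xi+kt|\ge t/2 .
\]
The first inequality gives $\|\Pi\cR p^\mu\|\lesssim\eps\|p^\mu\|$. Also $\|[D_t,\Pi]p^\mu\|\lesssim\eps\|p^\mu\|_1$. With \eqref{minor}, \eqref{late} and \eqref{quad}, it follows that
\[
\int_{t_1}^{t_*}\|D_t\Pi p^\mu\|\,dt\lesssim\beta .
\]
We differentiate $\sum_k\int\arctan(\xi/k)|\widehat{\Pi p^\mu}|^2d\xi$ in time and integrate over $[t_1,t_*]$. Using \eqref{Hm1}, we obtain
\[
\int_{t_1}^{t_*}\|v_2[p^\mu]\|^2dt\lesssim\int_{t_1}^{t_*}\|\Pi p^\mu\|_{-1}^2\,dt+\frac{\beta^2}T\lesssim\beta\sup_{[t_1,t_*]}\|\Pi p^\mu\|+\frac{\beta^2}T .
\]
Hence $\|\Pi p^\mu(t)\|\gtrapprox T^{-3/2-2\gamma}$ at some time $t\in[t_1,t_*]$, which we now fix.

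The second inequality on the support of $\Pi$ gives $\|\Pi f\|\le2t^{-1}\|\Gamma f\|$ whenever $f$ vanishes at the walls. This applies to $\omega^0$, for which $\|\Gamma\omega^0\|\lessapprox T^{-1}$. It also applies to $\omega^\mu$, because the walls are invariant under the flow. Therefore $\|\Gamma\omega^\mu(t)\|\gtrapprox T^{-1/2-2\gamma}$. In \eqref{profile} we have $|\p_y\Theta-t|\le3\eps T$, so the chain rule gives
\[
\|W(t)\|_{H^1}\gtrapprox\|\Gamma\omega^\mu(t)\|\gtrapprox T^{-1/2-2\gamma}.
\]

\emph{Step 3: interpolation.} On $[0,t_*]$ we have $\|\omega^\mu-\bar\omega\|\lessapprox T^{-3/2}$. Since $\av{\bar\omega}=0$, it follows that $\|\Theta-ty\|\lessapprox T^{-1/2}$. Hence $W'=W(t)-2\eps\phi\cos x$ satisfies
\[
\|W'\|\lesssim\|\omega^\mu-\bar\omega\|+\eps\|\Theta-ty\|\lessapprox T^{-3/2},\qquad \|W'\|_{H^1}\gtrapprox T^{-1/2-2\gamma}.
\]
By interpolation,
\[
\|W'\|_{H^s}\gtrsim\|W'\|_{H^1}^s\|W'\|^{1-s}\gtrapprox T^{s-3/2-2\gamma s}.
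\]
This tends to infinity with $K$, while $\|2\eps\phi\cos x\|_{H^s}$ and $\|\win\|_{\cA_\rho}$ tend to zero.
\end{proof}

\end{document}
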